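\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmi}{Theorem}
\renewcommand{\thethmi}{\Alph{thmi}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Div}{Div}
\newcommand{\integers}{\mathbb Z}
\newcommand{\wt}{\widetilde}
\newcommand{\hG}{\widehat G}
\newcommand{\nb}{\mathcal N}

\begin{document}
\title[A special group of intermediate divergence]{A special group of intermediate divergence that is neither thick nor relatively hyperbolic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a compact special cube complex whose fundamental group has divergence at least $e^{cn/\log n}$ and at most $e^{o(n)}$. This group is not hyperbolic relative to any collection of proper subgroups, and it is not thick of any order. Hence the dichotomy between thickness and relative hyperbolicity, and the gap between polynomial and exponential divergence, both fail for CAT(0) groups, for cocompactly cubulated groups, and for hierarchically hyperbolic groups. The group is built from a distorted malnormal free subgroup of a small-cancellation group, for which distinct translates of the convex hull overlap in sets of unbounded, but logarithmic, diameter.
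\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

A thick group is never relatively hyperbolic \cite{BDM}, and among the familiar cubulated groups there is no third possibility. One-ended right-angled Artin groups are thick \cite{BDM,BC}. By work of Behrstock--Hagen--Sisto and Caprace, every Coxeter group is thick or relatively hyperbolic \cite{BHS}. For a general group acting geometrically on a CAT(0) cube complex, Behrstock and Hagen showed that relative hyperbolicity and thickness of order one have closely parallel descriptions in terms of the simplicial boundary \cite{BH}; see \cite{ABR} for hierarchically hyperbolic groups. This suggests a way to prove the dichotomy in general. Start from the flats, and repeatedly merge pieces with unbounded coarse intersection. One expects to reach either the whole group or a peripheral structure.

We show that the dichotomy is false, even for the compact special groups of Haglund--Wise \cite{HW}. These are convex-cocompact subgroups of right-angled Artin groups, and in particular they are linear over $\integers$ and hierarchically hyperbolic \cite{HHS}.

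\subsection*{Divergence}
Strongly thick groups have polynomially bounded divergence \cite{BD}, while relatively hyperbolic groups have at least exponential divergence \cite[Theorem~1.3]{Sisto}. The problem of determining the divergence functions of CAT(0) groups goes back to Gersten \cite{Gersten}. Polynomials of every degree occur \cite{Macura,BD,BH}. Divergence that is neither polynomial nor exponential is known for infinitely presented groups \cite{OOS}, and Brady--Tran found finitely presented examples, such as $n^\alpha$ with $\alpha$ not an integer. They ask whether a CAT(0) group can have divergence that is neither polynomial nor exponential \cite[Question~1.1]{BT}. Our first result gives an example lying between all polynomials and the exponential.

\begin{thmi}[Intermediate divergence]\label{thm:A}
There is a compact special cube complex whose fundamental group $\Gamma_0$ satisfies, for some $c>0$ and all large $n$,
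\[e^{cn/\log n}\leq\Div_{\Gamma_0}(n)\leq e^{o(n)}.\]
\end{thmi}

\subsection*{Thickness and relative hyperbolicity}
Theorem~\ref{thm:A} rules out relative hyperbolicity and strong thickness. A separate argument rules out thickness in its weaker, original sense.

\begin{thmi}[Failure of the dichotomy]\label{thm:B}
The group $\Gamma_0$ is not hyperbolic relative to any collection of proper subgroups, and it is not thick of any order.
\end{thmi}

The groups with these two properties in \cite[Section~7]{BDM} are infinitely presented, and its authors ask for less pathological ones. In our example the merging process stops at a proper, finitely generated, malnormal subgroup, but this subgroup is distorted. The criteria for relative hyperbolicity in \cite{BH} and \cite{Genevois} assume that the candidate peripheral subgroups are quasiconvex, so they do not apply.

\subsection*{Overlaps of convex hulls}
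Most of the work takes place in a hyperbolic group. The following is a short form of Theorem~\ref{thm:subgroup}.

\begin{thmi}[Logarithmic overlaps]\label{thm:C}
There are a compact $C'(1/20)$ complex $X$, a finitely generated free subgroup $H\leq\pi_1X$, and an $H$-invariant convex subcomplex $\wt Z\subset\wt X$, coarsely equal to the convex hull of an $H$-orbit, with the following properties. The intersection of two distinct translates of $\wt Z$ has diameter at most logarithmic in its distance from the two corresponding translates of the orbit. On the other hand, there is a convex periodic $4$-valent tree in $\wt X$, each finite subtree of which lies in a translate of $\wt Z$. The subgroup $H$ is malnormal and is not quasiconvex.
\end{thmi}

The logarithmic bound gives the lower estimate in Theorem~\ref{thm:A}, and the tree gives the upper estimate. The last assertion shows that Swarup's question \cite[Q~1.8]{Bestvina} has a negative answer even for virtually special groups, the form recorded in \cite[Question~1.2]{Tran}. For positive results on that question see \cite{Mitra,Tran,DM}.

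The quotient $Z=H\backslash\wt Z$ is built from the space-time diagram of a computation. Its $2$-cells are decorated in the spirit of the Rips construction \cite{Rips}. The computation runs in stages, each of which builds a larger copy of the computer, as in the self-simulating systems of \cite{Gacs,DRS}. Each stage also builds a congruence cover of logarithmic girth and a pseudorandom coloring of it, and these make different parts of the next stage look different. This is modeled on Gromov's random labelings of graphs of large girth \cite{Gromov}. The difficulty is that an infinite labeling must be propagated by finitely many relators. We overcome it by coloring certain convex trees of edges, called bundles, instead of single edges.

Sections~\ref{sec:automaton}--\ref{sec:Z} prove Theorem~\ref{thm:C}. In Section~\ref{sec:group} we define a group $\Gamma$ with a compact special subgroup $\Gamma_0$ of finite index. Divergence and thickness are quasi-isometry invariants, and we study them for $\Gamma$ in Sections~\ref{sec:div} and~\ref{sec:thick}.

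\section{Preliminaries}\label{sec:prelim}

\subsection{Divergence and thickness}

\begin{defn}[Divergence]
For vertices $a,b,c$ of a Cayley graph, consider the infimal length of a path from $a$ to $b$ avoiding the open ball of radius $\frac12d(c,\{a,b\})-2$ about $c$. Then $\Div(n)$ is the supremum of these lengths over all triples with $d(a,b)\leq n$. Up to the usual equivalence of functions, it is a quasi-isometry invariant \cite{DMS}.
\end{defn}

We use only the following features of thickness; see \cite[Section~7]{BDM} and \cite[Section~1]{BH}. In a family of spaces that is \emph{uniformly thick of order $0$}, the members are uniformly coarsely connected. Moreover, there are an ultrafilter $\omega$ and scales $d_n\to\infty$ such that every based ultralimit of members rescaled by $1/d_n$ is connected, has more than one point, and has no cut-point. In a family that is \emph{uniformly thick of order at most $j+1$}, each member is covered by the $\tau$-neighborhoods of certain subsets, for a uniform $\tau$. These subsets form a uniformly thick family of order at most $j$. Any two of them in the same member are joined by a finite chain in which consecutive $\tau$-neighborhoods have unbounded intersection. A space is \emph{thick} if it belongs to such a family for some $j$.

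\subsection{Hyperbolic and special groups}
Throughout, ``virtually special'' means virtually compact special. We use the following results.

\begin{enumerate}
\item[(F1)] The fundamental group of a compact $C'(1/6)$ complex without proper powers is torsion-free, hyperbolic and virtually special \cite{Wise04,Agol}. A virtually special hyperbolic group acts geometrically on a CAT(0) cube complex \cite{BW}, and every such action has a special finite-index quotient complex \cite{Agol}. Each quasiconvex subgroup acts cocompactly on a convex subcomplex \cite{SW}.
\item[(F2)] A virtually special hyperbolic group embeds in some $GL_d(\integers)$. For each quasiconvex subgroup $C$, some finite-index subgroup $U$ retracts onto $C\cap U$ \cite{HW}. Quasiconvex subgroups and their double cosets are separable \cite{HW,Minasyan}.
\item[(F3)] Let $\{C_i\}$ be a finite malnormal family of quasiconvex subgroups of a hyperbolic group $U$, let $C_i'\trianglelefteq C_i$, and let $\overline U=U/\langle\langle\bigcup C_i'\rangle\rangle$. If the $C'_i$ avoid a certain finite subset of $U-\{1\}$, then the groups $C_i/C_i'$ embed in $\overline U$, which is hyperbolic relative to them \cite{Osin}. If $U$ is virtually special, and the $C_i'$ have finite index and lie in certain finite-index subgroups of the $C_i$, then $\overline U$ is hyperbolic and virtually special \cite{WiseBook,AGM}.
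\item[(F4)] An acylindrical HNN extension of a hyperbolic group $U$ over quasiconvex subgroups is hyperbolic, and $U$ is quasiconvex in it \cite{BF,Kapovich}. It is virtually special if $U$ is \cite[Theorem~13.3]{WiseBook}.
\end{enumerate}

We also use two standard facts. In a hyperbolic group, large powers of finitely many infinite-order elements, no two of which have a common nontrivial power, freely generate a quasiconvex subgroup. For subgroups $U,V$ of a finitely generated group, $\nb_\kappa(U)\cap\nb_\kappa(gV)$ lies in a bounded neighborhood of $U\cap gVg^{-1}$.

\subsection{Small cancellation}
In a $2$-complex, distances, geodesics and convexity refer to the $1$-skeleton. A \emph{corner} of a $2$-cell is the unordered pair of edge-ends at one vertex of its boundary path.

\begin{defn}[Full immersion]
An immersion $Y\to X$ of $2$-complexes is \emph{full} if, whenever a path in $Y$ maps to a subpath of the boundary of a $2$-cell $R$ of length at least $|\partial R|/20$, it extends to a lift of $R$ to $Y$.
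\end{defn}

\begin{lem}\label{lem:full}
Let $X$ be a compact $C'(1/20)$ complex.
\begin{enumerate}
\item If $Y$ is connected and $Y\to X$ is full, then each lift $\wt Y\to\wt X$ is an embedding with convex image.
\item For each $\kappa$ there is $\kappa'$ with the following property. Let $\wt Y_1,\wt Y_2$ be two such images, let $x,x'$ be vertices within $\kappa$ of both, and suppose $d(x,x')>\kappa'$. Then $x$ is within $3\kappa$ of $\wt Y_1\cap\wt Y_2$.
\end{enumerate}
In particular, if an element of infinite order stabilizes $\wt Y_1$ and $\wt Y_2$, then their intersection is infinite.
\end{lem}

\begin{proof}
By Greendlinger's lemma \cite[Theorem~9.4]{MW}, a reduced disc diagram other than a vertex or a single $2$-cell has at least two spurs or shells. The outer path of a shell contains more than $17/20$ of its perimeter.

(1) Let $\alpha$ be a geodesic joining the images of two vertices of $\wt Y$. Choose a path $\beta$ in $\wt Y$ between these vertices, and a disc diagram between $\alpha$ and the image of $\beta$, minimizing first the area and then $|\beta|$. No $2$-cell meets $\beta$ in an arc containing $1/20$ of its perimeter, since otherwise we could push $\beta$ across it. No $2$-cell meets $\alpha$ in an arc containing more than half of its perimeter. After we remove spurs at the ends of $\alpha$, no spurs remain. The diagram is not a single cell. Nor can it have two shells, since the outer path of one of them would consist of at most two such arcs, at most one of them on $\alpha$. So it is a vertex, and $\beta$ maps to $\alpha$.

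(2) Near each of $x,x'$ take a geodesic of length at most $2\kappa$ from $\wt Y_1$ to $\wt Y_2$, and pass to minimal subpaths $\alpha,\alpha'$ joining $\wt Y_1$ to $\wt Y_2$. Suppose $\alpha$ is nontrivial. Complete $\alpha,\alpha'$ to a quadrilateral by paths $\beta_i$ in $\wt Y_i$, and minimize as before. For large $\kappa'$, no $2$-cell meets both $\alpha$ and $\alpha'$. There is no shell, because $\frac12+\frac2{20}<\frac{17}{20}$. The only possible spur is at $\alpha'$, when $\alpha'$ is trivial. This contradicts Greendlinger's lemma, so $\alpha$ is a point of $\wt Y_1\cap\wt Y_2$.
\end{proof}

\section{An automaton on graphs}\label{sec:automaton}

\subsection{Local rules}
Fix finite sets of \emph{labels}, \emph{types} and \emph{registers}. A \emph{configuration} is a finite graph with labeled vertices and typed, oriented edges. Each vertex has at most one incoming and one outgoing edge of each type, and carries a loop of a distinguished type, its \emph{idle loop}. Each register of each vertex has a \emph{content}. Contents will be functions with values in a cyclic group $\integers/A$. They are not part of the label, and they will never influence the computation.

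Fix a radius. The \emph{view} from a vertex is the labeled ball of that radius about it in the universal cover of the configuration with its idle loops removed.

\begin{defn}[Local rule]
A \emph{local rule} replaces a configuration by a new one, whose vertices are \emph{children} of the old vertices. Children of the same vertex have distinct labels. The view from a vertex determines:
\begin{enumerate}
\item the labels of its children;
\item for each edge leaving one of its children, the type of the edge, the label of its terminal vertex, and a vertex of the view representing the parent of that terminal vertex;
\item for each register of each child, a register of a vertex of the view whose content is to be copied into it, and whether the constant $1$ is then added.
\end{enumerate}
In the configurations to which the rule applies, each label records the types and directions of the incident edges.
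\end{defn}

\subsection{The machine}
Fix an integer $r$, to be specified in Section~\ref{sec:tables}. For large $K$, the \emph{initial configuration} consists of a tape with cells $0,\dots,K+r-1$, edges from $x$ to $x+1$, idle loops, and, for $1\leq i\leq r$, a \emph{chord} of type $i$ from $0$ to $K+i-1$. A binary program is written on the tape, and the head of a fixed universal Turing machine stands at cell $0$. The label $a_0$ of that cell does not depend on $K$ or on the program. The labels that can occur in initial configurations are called \emph{initial}.

The \emph{main} registers are $2r$ \emph{clocks}, indexed by $(i,v)$ with $1\leq i\leq r$ and $v\in\{1,2\}$, a \emph{base}, a \emph{store}, and four \emph{legacy registers} numbered $0,1,2,3$. There is also a \emph{scratch} register, and one \emph{output} register for each main register. Let $I$ be the set of all registers.

In one step, the Turing machine makes a move and each cell has one child, which we identify with it. When the head leaves the right end of the tape, the last cell has a second child, which extends the tape. Clock $(i,v)$ of cell $x$ is copied from the same clock of cell $x-v$, or of cell $x-v+K+i$ if $x<v$. The chords make this local. Other registers are copied from the parent. In addition, the machine can do the following.
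\begin{enumerate}
\item It can copy any register of the scanned cell, or of a neighboring cell, into the scratch register or an output register of the scanned cell. It can add $1$ to an output register.
\item It can join two cells by an edge of one of four types $0,1,0',1'$. To do so it creates a loop of an auxiliary type, drags one end along with the head, and finally changes the type.
\item It can \emph{mark} the scanned cell with a symbol $\circ$, or with a symbol $a^*$, where $a$ is an initial label.
\item It can halt and start a firing squad algorithm \cite{Waksman} on the tape. This brings all cells into a firing state simultaneously, in linear time.
\end{enumerate}
In the step after firing, only the marked cells have children. Each child is labeled by the mark alone, and only idle loops and edges of types $0,1,0',1'$ survive. Registers are updated as usual. The result is the \emph{final configuration}.

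All of this is a local rule for a suitable radius. The rule depends on $r$, but not on the program, on $K$, or on $A$.

\section{Two small-cancellation complexes}\label{sec:complexes}

\subsection{The complex $X_0$}
Let $M$ be a large prime. The vertices of $X_0$ are the labels, including the marks. For each triple (label, type, label) there are $M$ parallel \emph{horizontal} edges. For each ordered pair of labels there are $M$ parallel \emph{vertical} edges, thought of as pointing up from parent to child. If $\Xi$ is a configuration, let $\Xi^M$ be obtained by replacing each edge by $M$ parallel copies. It immerses in $X_0$.

\begin{defn}[Code]\label{defn:code}
Give the horizontal edges of $X_0$ distinct binary names of a common length $O(\log M)$. Let $\Theta$ be a finite graph immersed in the horizontal subgraph of $X_0$ spanned by the initial labels. Its \emph{code} is the following configuration. Each vertex of $\Theta$ over $a$ becomes a vertex labeled $a^*$. It is the root of a binary tree, with edges of types $0,1$, whose branches spell the names of its outgoing edges. It is also the root of a tree, with edges of types $0',1'$, whose branches spell the names of its incoming edges. The two leaves belonging to an edge $e$ of $\Theta$ are identified to a vertex $y(e)$. All vertices other than roots are labeled $\circ$, and idle loops are added.
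\end{defn}

A \emph{pattern} is a finite labeled tree $T$ with an idle loop added at each vertex, and with two specified vertices $u,u'$. We consider the following \emph{productions}.
\begin{itemize}
\item For each view on which the rule is defined, and each child of its center, there is a \emph{vertex production}. Here $T$ is the view and $u=u'$ is its center.
\item For each such view, each edge leaving a child of its center, and each of the $M$ corresponding edges $e$ of $X_0$, there is an \emph{edge production}. Here $T$ is the view, and $u,u'$ represent the parents of the two ends. The rule gives a source in $T$, and an increment $0$ or $1$, for each register of the initial vertex of $e$.
\item For each initial label $a$ there is a \emph{restart} vertex production. Here $T$ has one vertex, labeled $a^*$, and the child is labeled $a$.
\item For each horizontal edge $e$ between initial labels there is a \emph{restart} edge production. Here $T$ is the path from root to root through $y(e)$, as in Definition~\ref{defn:code}. The source of a main register is the corresponding output register of $y(e)$. All other registers have the same source as the base. The increments are $0$.
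\end{itemize}

For each production choose a closed walk $\tau$ in $T$, based at $u$ and of odd length, that traverses every edge and loop. Let $w$ consist of $\tau^{800}$, then the shortest path from $u$ to $u'$, and then at most seven idle loops. An edge production contributes one $2$-cell to $X_0$, with boundary path
\[t\,e\,(t')^{-1}W^{-1}.\]
Here $t,t'$ are vertical edges with the appropriate endpoints, and $W$ is obtained from $w$ by choosing one of the $M$ copies at each step. A vertex production contributes $M-1$ cells with boundary paths $t(t')^{-1}W^{-1}$, where the pairs $\{t,t'\}$ form a spanning tree on the set of $M$ vertical edges from the label of $u$ to the label of the child. The number of final idle loops is chosen to make each perimeter divisible by $8$.

\begin{lem}\label{lem:corners}
For large $M$, the copies can be chosen so that consecutive edges of each boundary path are distinct and no corner occurs twice. In particular, $X_0$ satisfies $C'(1/20)$.
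\end{lem}

\begin{proof}
Number parallel copies by $\integers/M$. Give the vertex productions distinct integers $j$ with $0<j<M/2$, and use all but one of the pairs $\{m,m+j\}$ as the pairs $\{t,t'\}$. After these edges and the edges $e$ have been placed, no corner is repeated and each edge has been used $O(1)$ times. There are $O(M\log M)$ positions left. Fill them one at a time. Choose a copy that has been used fewer than $\sqrt M$ times, that differs from the edges in the adjacent positions, and that has not yet been adjacent to either of them in a boundary path. These conditions exclude only $O(\sqrt M\log M)$ copies.
\end{proof}

Number the positions of each boundary path cyclically, and divide them into eight \emph{classes} by residue modulo $8$. A \emph{window} is a subpath of length $8|\tau|$ of the part of $W$ coming from $\tau^{800}$. Since $|\tau|$ is odd, a window contains, for each vertex of $T$ and each class, an edge of that class coming from the idle loop at that vertex. The remainder of the boundary path has length at most $|\tau|+10$. Hence
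\begin{equation}\label{eq:window}
\text{every subpath of $\partial R$ of length at least $|\partial R|/20$ contains a window.}
\end{equation}

\subsection{The colored complex $X$}
Fix $A\geq2$. The complex $X$ has the same vertices as $X_0$. It has one edge for each edge of $X_0$ and each \emph{color} in $(\integers/A)^I$. For each $2$-cell $R$ of $X_0$, with pattern $T$, and each function
\[g\colon\integers/8\times T^{(0)}\times I\to\integers/A,\]
there is a $2$-cell of $X$ over $R$. A boundary edge of class $j$ is colored as follows. An edge of $W$ whose initial vertex comes from $v\in T$ has color $g(j,v,\cdot)$. The edges $t,t'$ have colors $g(j,u,\cdot)$ and $g(j,u',\cdot)$ respectively. The $i$th coordinate of the color of $e$ is $g(j,v,i')$ plus the prescribed increment, where register $i'$ of $v$ is the source of register $i$.

The colors along any window determine $g$. By Lemma~\ref{lem:corners} and \eqref{eq:window}, $X$ is a compact $C'(1/20)$ complex without proper powers. Put $G_0=\pi_1X_0$ and $G=\pi_1X$. By (F1), both groups are torsion-free, hyperbolic and virtually special.

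\subsection{Bundles}

\begin{defn}[Bundle]
In a covering space of $X_0$, consider the equivalence relation on edges generated by lying in a common class of a common $2$-cell. Its equivalence classes are \emph{bundles}. For a bundle $\beta$ of $\wt X_0$, let $C_\beta\leq G_0$ be its stabilizer, and let $N(\beta)$ be the union of $\beta$ and the $2$-cells having a class in $\beta$.
\end{defn}

\begin{lem}\label{lem:bundles}
Each $N(\beta)$ is convex and $C_\beta$-cocompact, and distinct edges of $\beta$ are at distance at least $7$. For $\beta\neq\beta'$, the diameter of $N(\beta)\cap N(\beta')$ is uniformly bounded, and $C_\beta\cap C_{\beta'}=1$.
\end{lem}

\begin{proof}
Take the disjoint union of the edges of a bundle of $X_0$. For each $2$-cell and each of its classes lying in this bundle, attach a copy of the cell along that class. The resulting compact complex immerses in $X_0$, because corners do not repeat. Any immersed path of length three in it traverses a corner of one of its cells, since the attaching edges are seven apart. That corner determines a cell of $X_0$, so the immersion is full. By Lemma~\ref{lem:full}, $N(\beta)$ is a convex copy of its universal cover, which is a tree of $2$-cells glued along the edges of $\beta$. This proves the first sentence.

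A sufficiently long geodesic in $N(\beta)$ has subpaths of length seven on two cells sharing an edge $e\in\beta$. If it also lies in $N(\beta')$, then so do these two cells, by the observation about paths of length three. Two cells of $N(\beta')$ can share only an edge of $\beta'$, so $\beta=\beta'$. The last assertion now follows from Lemma~\ref{lem:full}.
\end{proof}

\begin{lem}\label{lem:many}
There is $\delta>0$ with the following property. Let $\gamma$ be a geodesic of length $\ell\geq10$ in $\wt X_0$, and select some of its edges so that any five consecutive edges include two selected ones. Then the selected edges lie in at least $\delta\ell$ distinct bundles.
\end{lem}

\begin{proof}
For each bundle containing a selected edge, take the smallest subpath of $\gamma$ containing all of its edges on $\gamma$, and extend it by four edges at each end where possible. By Lemma~\ref{lem:bundles} and local finiteness, these intervals have bounded multiplicity and bounded pairwise overlaps. So the number of intersecting pairs is at most a constant times the number of intervals. Each of the $\ell-4$ subpaths of length five lies in two distinct intervals, and each pair of intervals accounts for boundedly many such subpaths.
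\end{proof}

\section{Finite covers that separate bundles}\label{sec:covers}

\begin{prop}\label{prop:covers}
There are $\epsilon_0>0$ and a representation $\rho^*\colon G_0\to GL_d(\integers)$ with the following properties. For all large $m$, let $\Sigma(m)\to X_0$ be the cover corresponding to the kernel of $\rho^*$ modulo $m$.
\begin{enumerate}
\item Distinct bundles of $\wt X_0$ at distance at most $\epsilon_0\log m$ have distinct images in $\Sigma(m)$.
\item Let $\gamma\neq\gamma'$ be lifts to $\Sigma(m)$ of one immersed path of length three. Then at most one edge of $\gamma$ lies in the same bundle as the corresponding edge of $\gamma'$.
\end{enumerate}
\end{prop}

\begin{proof}
Call two distinct bundles of $\wt X_0$ \emph{neighbors} if they contain edges of a common immersed path of length three. There are finitely many orbits of such pairs. By separability, there is a finite-index subgroup $G_1\trianglelefteq G_0$ such that neighbors always lie in different $G_1$-orbits.

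\textbf{Retractions:} By Lemma~\ref{lem:bundles}, the groups $C_\beta\cap G_1$, one for each $G_1$-orbit, form a malnormal family of quasiconvex subgroups of $G_1$. Choose a $G_0$-equivariant family of finite-index subgroups $C'_\beta\trianglelefteq C_\beta$, contained in $G_1$ and deep enough for the finitely many applications of (F3) that follow.

Let $\alpha$ run over representatives of the $G_0$-orbits of bundles. Kill in $G_1$ all $C'_\beta$ with $\beta\notin G_1\alpha$. The quotient is hyperbolic and virtually special by the second part of (F3). The group $C_\alpha\cap G_1$ embeds in it as a quasiconvex subgroup, by the first part of (F3) applied with trivial kernel at $\alpha$. By (F2) we obtain a finite-index subgroup $U_\alpha\leq G_1$ and a retraction
\[p_\alpha\colon U_\alpha\to C_\alpha\cap U_\alpha\]
whose kernel contains $C'_\beta$ for every $\beta\notin G_1\alpha$.

\textbf{The representation:} If $\beta,\beta'$ are neighbors and $c\in C_\beta-C'_\beta$, then $c\notin C_{\beta'}C'_\beta$. By separability of double cosets, there is a finite-index subgroup $G_2\trianglelefteq G_0$ with
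\begin{equation}\label{eq:G2}
C_\beta\cap C_{\beta'}G_2\subseteq C'_\beta\qquad\text{for all neighbors }\beta,\beta'.
\end{equation}
Let $\rho$ be a faithful integral representation of $G_0$ containing the permutation representation on $G_0/G_2$ as a summand. Put
\[\rho^*=\rho\oplus\bigoplus_\alpha\operatorname{Ind}_{U_\alpha}^{G_0}(\rho\circ p_\alpha).\]
The induced representation has one block for each coset $gU_\alpha$. An element $c$ acts as the identity on this block modulo $m$ exactly when $g^{-1}cg\in U_\alpha$ and $\rho(p_\alpha(g^{-1}cg))\equiv1$.

\textbf{Proof of (2):} The lifts differ by a nontrivial deck transformation. So it suffices to show that if $\beta,\beta'$ are neighbors, $c\in C_\beta$, $c'\in C_{\beta'}$ and $\rho^*(c)\equiv\rho^*(c')$, then $\rho^*(c)\equiv1$. By \eqref{eq:G2}, $c\in C'_\beta$ and $c'\in C'_{\beta'}$. For any $g$ and $\alpha$, at least one of $g^{-1}\beta,g^{-1}\beta'$ lies outside $G_1\alpha$. Hence one of $c,c'$ is the identity on the block $gU_\alpha$, and so both are, modulo $m$. Now choose $g,\alpha$ with $g\alpha=\beta$. Then $g^{-1}cg$ lies in $C_\alpha\cap U_\alpha$ and is fixed by $p_\alpha$. Thus $\rho(c)\equiv1$ as well.

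\textbf{Proof of (1):} Suppose two bundles at distance at most $t$ have the same image. By cocompactness we may take them to be $\alpha$ and $g\alpha$, where $|g|=O(t+1)$ and $\rho^*(g)\equiv\rho^*(c)$ for some $c\in C_\alpha$. After multiplying $g$ and $c$ on the right by one of finitely many elements of $C_\alpha$, we may assume $c\in U_\alpha$. Then $g\in U_\alpha$ and
\[\rho(p_\alpha(g))\equiv\rho(p_\alpha(c))=\rho(c)\equiv\rho(g).\]
The entries of the first and last matrices are at most $e^{O(t+1)}$ in absolute value. If $t\leq\epsilon_0\log m$, with $\epsilon_0$ small and $m$ large, these matrices are therefore equal. So $g=p_\alpha(g)\in C_\alpha$.
\end{proof}

Set
\[K_k=2^{2^k},\qquad\Sigma_k=\Sigma\bigl(\lfloor K_k^{1/(4d^2)}\rfloor\bigr),\qquad\ell_k=\lfloor\epsilon\log_2K_k\rfloor,\]
where $\epsilon>0$ is small. We only use indices $k\geq k_0$, where $k_0$ is large and is chosen last. The degree of $\Sigma_k$ is at most $K_k^{1/4}$, so $\Sigma_k$ has fewer than $K_{k-1}$ edges. Distinct bundles at distance at most $\ell_k$ remain distinct in $\Sigma_k$. Let $\mathcal B_k$ be the set of bundles of $\Sigma_k$, numbered by an injection $\nu\colon\mathcal B_k\to\{0,\dots,K_{k-1}-1\}$. Finally, let
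\[\Omega_k=\Sigma_{k_0}\times_{X_0}\dots\times_{X_0}\Sigma_k,\qquad\Omega_{k_0-1}=X_0.\]
This is a possibly disconnected cover of degree at most $K_k^{1/2}$.

\section{A malnormal subgroup with logarithmic overlaps}\label{sec:Z}

\subsection{The program}
We will choose \emph{tables}
\[f_k\colon\mathcal B_k\times\{0,\dots,2K_k\}\to\integers/A.\]
They determine functions on $\mathcal B_{k_0}\times\dots\times\mathcal B_k$, namely
\[F_{k,\kappa}(\beta_{k_0},\dots,\beta_k)=\sum_{j<k}f_j(\beta_j,0)+f_k(\beta_k,\kappa),\]
and we put $F_{k_0-1,\kappa}=0$. We evaluate such a function on an edge of $\Omega_k$ by taking the bundles of the images of the edge.

\emph{Stage $k$} is the run of the machine from the initial configuration $B_k$ with $K=K_k$. The program is described below, and is the same in all stages. The registers of cell $x$ begin with the following contents.
\begin{center}
\begin{tabular}{ll}
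clock $(i,v)$ & $F_{k,\,-x\bmod(K+i)}$\\
base, scratch, outputs & $F_{k,0}$\\
store & $F_{k,x}$\\
legacy $0,1,2,3$ & $F_{k-1,\kappa}$ for $\kappa=0,\ x\bmod K_{k-1},\ \lfloor x/K_{k-1}\rfloor,\ \nu(\beta_k)$
\end{tabular}
\end{center}
Thus at time $n$, clock $(i,v)$ of cell $x$ contains $F_{k,\,(vn-x)\bmod(K+i)}$. The base and legacy register $0$ are the same at all cells and times of the stage.

Once the last variable $\beta_k$ is fixed, each entry in this list has the form $F_{k-1,\kappa}+\text{constant}$, with $\kappa\leq K_{k-1}$. This is what allows one stage to prepare the next.

The program contains descriptions of $X_0$, $\rho^*$ and the numerical parameters, and it can read its own text. In stage $k$ it first walks along the tape to find $K_k$. Then it does the following.
\begin{enumerate}
\item \emph{Wiring.} It computes $\Theta_{k+1}=B_{k+1}^M\times_{X_0}\Sigma_{k+1}$, and builds the code of this graph by marking cells and joining them.
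\item \emph{Computing.} It computes $f_{k_0},\dots,f_{k+1}$ as in Section~\ref{sec:tables}.
\item \emph{Loading.} Let $e$ be an edge of $\Theta_{k+1}$, starting over cell $x$ and lying over the bundle $\beta\in\mathcal B_{k+1}$. For each main register, take its initial content at cell $x$ in stage $k+1$, and set $\beta_{k+1}=\beta$. The machine puts the resulting function in the corresponding output register of $y(e)$. It does so by carrying $F_{k,\kappa}$ from the store of cell $\kappa$ through scratch registers, and then adding the constant.
\item \emph{Firing.} The final configuration is the code of $\Theta_{k+1}$.
\end{enumerate}

\subsection{The complex $Z$}
Build a complex $S_k$ immersed in $X_0$ as follows. Its \emph{levels} are the graphs $\Xi^M$, for the successive configurations $\Xi$ of stage $k$, followed by $\Theta_{k+1}$. The vertices of $\Theta_{k+1}$ are regarded as children of the roots of its code. Join each parent to each of its children by $M$ vertical edges. For each vertex and each horizontal edge above the first level, attach the cells of the production that creates it.

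The top level of $S_k\times_{X_0}\Omega_k$ and the bottom level of $S_{k+1}\times_{X_0}\Omega_{k+1}$ are both $B_{k+1}^M\times_{X_0}\Omega_{k+1}$. Gluing along these levels gives a complex $Z$ immersed in $X_0$, with levels numbered $0,1,2,\dots$. A vertex \emph{belongs to stage $k$} if it lies over a configuration of that stage, and an edge belongs to the stage of its initial vertex. The part of $Z$ from stage $k$ onward maps to $\Omega_k$.

Color each edge of stage $k$ by evaluating the contents of the registers of its initial vertex on its image in $\Omega_k$.

\begin{lem}\label{lem:Zfull}
The coloring defines an immersion $Z\to X$. Both $Z\to X$ and $Z\to X_0$ are full, and $Z$ deformation retracts to its level $0$, which is a finite graph.
\end{lem}

\begin{proof}
Consider a $2$-cell of $S_k\times_{X_0}\Omega_k$, with pattern $T$. All of its edges of class $j$ determine the same element of $\mathcal B_{k_0}\times\dots\times\mathcal B_k$. Let $g(j,v,i)$ be the value at this element of the content of register $i$ at the image of $v$. The boundary of the cell is then colored as prescribed by $g$. For the top edge of a restart cell, this is exactly what the loading step ensures. So $Z$ maps to $X$.

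Suppose a window of a cell $R$ of $X_0$ lifts to $Z$. It lies in a single level, and projects to a configuration $\Xi$. Since the window traverses all of $T$, we obtain a map $T\to\Xi$ preserving labels and types. If $T$ is a view, then it is the view from the image of $u$, because labels record incident edges. If $T$ is a restart pattern, then $\Xi$ is a code and the image of $T$ represents a vertex or an edge of the encoded graph. In both cases the production is applied at this place, so the window extends to a lift of $R$. The colors on the window determine the color of this lift. Fullness of both maps follows from \eqref{eq:window}.

Finally, each layer collapses to the level below it. First collapse the cell of each edge production from its top edge. Then use the spanning trees to collapse all but one vertical edge below each vertex, and collapse that edge.
\end{proof}

\subsection{Choosing the tables}\label{sec:tables}
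Write $K=K_k$. Call an exponent \emph{absolute} if it is independent of all parameters, including $r$. Implied multiplicative constants may depend on $r,X_0,\rho^*,\epsilon,A$, but not on $k$ or $k_0$.

Let $\gamma$ be a path of length $\ell_k$ in $Z$ that starts in stage $k$ and does not enter an earlier stage. It stays in stage $k$ and the first $\ell_k$ levels of stage $k+1$. We attach to $\gamma$ one \emph{word} $(\kappa_1,\dots,\kappa_{\ell_k})$ for each clock, and one for each of the legacy registers $1,2,3$. For a clock, if the $p$th edge is in stage $k$, then $\kappa_p$ is the index $(vn-x)\bmod(K+i)$ at its initial vertex. For a legacy register, if the $p$th edge is in stage $k+1$, then $\kappa_p$ is $x\bmod K$, $\lfloor x/K\rfloor$ or $\nu(\beta_{k+1})$ respectively. In these cases the register gives the edge the color $F_{k,\kappa_p}$. In all other cases put $\kappa_p=0$.

The tables influence the run, so we need to control the words before choosing the tables.

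\begin{lem}\label{lem:words}
There is an absolute $b_0$ such that, if $\epsilon$ is small, a list $\mathcal W_k$ containing all these words can be computed in time $O(K^{b_0})$ from $k$ and the program, without computing any table.
\end{lem}

\begin{proof}
Wiring uses no table. It ends at a time $n_0$ bounded by a polynomial in $K$ of absolute degree, and we can simulate it. Afterwards the graph changes only by extension of the tape, and by the deletions in the last step.

Form a model graph with vertices $(x,n)$ for all $x,n\geq0$. At height $n$ put the edges of the configuration at time $\min(n,n_0)$, with the tape extended to infinity. Join $(x,n)$ to $(x,n+1)$ and to $(x+1,n+1)$. For each $n$, add a copy of the graph whose vertices are pairs (vertex of $B_{k+1}$, vertex of $\Sigma_{k+1}$) and whose edges are pairs of edges. If wiring makes $x$ a root, join $(x,n)$ to the vertex of this copy that it represents.

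The degree of the model graph is bounded by a constant $D_0$ depending only on $X_0$. The graph $B_{k+1}$ is unchanged during the first $\ell_k$ steps of stage $k+1$. Hence every $\gamma$ as above gives a path in the model graph, and that path determines its words. Where $x$ exceeds the length of the tape at time $n_0$, or $n$ exceeds $n_0$, the model graph is invariant under translation of that coordinate. Translation by $K+i$ preserves the words of the clocks $(i,v)$ and of the legacy registers. So each word arises from a path starting at some $(x,n)$ with $x,n\leq n_0+4K$. Choose $\epsilon$ so that $D_0^{\ell_k}\leq K$, and list these paths.
\end{proof}

We also take $\epsilon$ so small that at most $K$ paths of length $\ell_k$ leave any vertex of $X_0$. Suppose the $f_j$ with $j<k$ have been chosen, and regard the entries of $f_k$ as unknowns.

\textbf{Frozen entries:} Fix a vertex $o$ of $\wt X_0$ over $a_0$. For each bundle $\beta$ with an edge in the ball $B(o,\log k)$, and for all $\kappa$, prescribe the entry $f_k(\beta,\kappa)$ so that $F_{k,\kappa}$ vanishes on the image of $\beta$. This is consistent, since these bundles remain distinct in $\Sigma_k$. Their number is polynomial in $k$, and hence is $o(\ell_k)$.

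\textbf{Tests:} A \emph{test} is one of the following systems of equations, indexed by $1\leq p\leq\ell_k$.
\begin{enumerate}
\item[(T1)] Let $k_0-1\leq j\leq k$. Let $\gamma$ in $\Omega_k$ and $\gamma'$ in $\Omega_j$ be paths of length $\ell_k$ with the same image in $X_0$, and with edges $\gamma_p,\gamma'_p$. The equations are $F_{k,0}(\gamma_p)=F_{j,0}(\gamma'_p)$.
\item[(T2)] Take a path of length $\ell_k$ in $\Sigma_k$, with edges in the bundles $\beta_p$, and two words $\kappa,\kappa'\in\mathcal W_k$. The equations are $f_k(\beta_p,\kappa_p)=f_k(\beta_p,\kappa'_p)$.
\end{enumerate}
Each equation prescribes one unknown, or the difference of two. Discard the equations in which the two unknowns coincide. Fix a positive rational $\delta'\leq\delta/(2r+3)$. A test is \emph{substantial} if its remaining equations involve at least $\delta'\ell_k$ bundles.

\begin{lem}\label{lem:tables}
If $A$ is large and then $k_0$ is large, there is a table $f_k$ with the prescribed frozen entries that violates an equation of every substantial test. One can be computed in time polynomial in $K$, of absolute degree.
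\end{lem}

\begin{proof}
Choose the unfrozen entries independently and uniformly. A substantial test involves at least $\delta'\ell_k/2$ of them. So it contains a sequence of at least $\delta'\ell_k/4$ equations, each involving an unfrozen unknown absent from the earlier ones. The test is therefore satisfied with probability at most $A^{-\delta'\ell_k/4}$. There are $O(K^{2b_0+3})$ tests. If $A^{\delta'\epsilon/4}>2^{2b_0+3}$, the expected number of satisfied substantial tests is less than $1$ for large $k$.

Fix the entries one at a time without increasing the conditional expectation, as in \cite{ES}. Each conditional probability is found by solving a system of $\ell_k$ equations of the above form, so this takes polynomial time of absolute degree.
\end{proof}

\textbf{The order of the choices:} Every task of stage $k$ takes time polynomial in $K_{k+1}=K^2$, of absolute degree. So does its execution by the universal machine. Thus the stage lasts $O(K^b)$ steps for an absolute integer $b\geq1$. We set $r=b+2$. Then we choose, in order, $X_0$, the data $\rho^*,\delta',\epsilon$, the integer $A$, and finally $k_0$. Each stage now lasts at most $K^{b+1}$ steps, and its tape has at most $2K^{b+1}$ cells. The least common multiple of $K+1,\dots,K+r$ is at least $K^r/r!$, which exceeds $4K^{b+1}$. The clock indices therefore determine $n-x$ and $2n-x$, so
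\begin{equation}\label{eq:clocks}
\text{distinct pairs $(x,n)$ in one stage differ in the index of some clock.}
\end{equation}

\subsection{Overlaps}
Call a path in $Z$ \emph{rising} if it never goes below its initial level and its image in $X_0$ lifts to a geodesic of $\wt X_0$.

\begin{prop}\label{prop:overlap}
Let $\gamma$ be a rising path of length $\ell_k$ starting in stage $k$. Then its colors are not all zero, and no other path starting in a stage $j\leq k$ has the same image in $X$.
\end{prop}

\begin{proof}
The colors of $\gamma$ determine the values $F_{k,0}(\gamma_p)$. They are shown by the base in stage $k$, and by legacy register $0$ in stage $k+1$. By Lemma~\ref{lem:many} and Proposition~\ref{prop:covers}(1), $\gamma$ meets at least $\delta\ell_k$ bundles of $\Sigma_k$. If its colors were zero, a substantial test (T1) with $j=k_0-1$ would be satisfied.

Let $\gamma'\neq\gamma$ start in stage $j\leq k$ and have the same image in $X$. The two paths differ at every vertex, since $Z\to X$ is an immersion. The vertical edges between stages are recognizable in $X_0$, so both paths change stage at the same moments. Hence $\gamma'$ lies in stages $j$ and $j+1$, and
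\begin{equation}\label{eq:base}
F_{k,0}(\gamma_p)=F_{j,0}(\gamma'_p)\qquad\text{for all }p.
\end{equation}

\textbf{Different stages:} If $j<k$, then \eqref{eq:base} is a substantial test for $f_k$, which is a contradiction.

\textbf{Different images in $\Omega_k$:} Suppose $j=k$, and let $i\leq k$ be the largest index for which the images in $\Sigma_i$ differ. Cancelling the later terms of \eqref{eq:base} gives $F_{i,0}(\gamma_p)=F_{i,0}(\gamma'_p)$. By Proposition~\ref{prop:covers}(2), among any three consecutive positions there are two at which the edges lie in different bundles of $\Sigma_i$. By Lemma~\ref{lem:many}, the first $\ell_i$ equations form a substantial test for $f_i$. This is again a contradiction.

\textbf{The same image in $\Omega_k$:} Select a position if the words of $\gamma$ and $\gamma'$ for some register differ there. Every position in stage $k$ is selected, by \eqref{eq:clocks}. Consider three consecutive positions in stage $k+1$. There the paths are on the same level. If their projections to $S_{k+1}$ differ, they lie over different cells $x$, and all three positions are selected. Otherwise their projections to $\Sigma_{k+1}$ differ, and two positions are selected, by Proposition~\ref{prop:covers}(2).

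An interior edge of $\gamma$ in stage $k$ is adjacent to another edge in stage $k$. Looking at the middle three of any five consecutive edges, we conclude that two of the five are selected. By Lemma~\ref{lem:many}, the selected edges lie in at least $\delta\ell_k$ bundles of $\Sigma_k$. Hence for one of the $2r+3$ registers, the two words give a substantial test (T2). The colors agree, and the terms $f_i(\beta_i,0)$ with $i<k$ are the same on both paths. So this test is satisfied, which is the final contradiction.
\end{proof}

Let $Y\subset X$ be the rose formed by two of the $M$ copies of the idle loop at $a_0$, both with color zero. By Lemma~\ref{lem:corners}, a path in $Y$ that lies on a $2$-cell has length at most five. So $Y\to X$ is full. Let $E$ be the stabilizer of a lift $\wt Y\subset\wt X$. Distinct translates of $\wt Y$ are disjoint, so by Lemma~\ref{lem:full}, $E$ is a malnormal quasiconvex free subgroup of $G$ of rank two.

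Consider the vertex at the bottom of stage $k+1$ lying over cell $0$ and over the image of $o$ in $\Omega_{k+1}$. Because of the frozen entries, every path in $Y$ of length at most $\log k$ lifts to $Z$ at this vertex. Now $Z$ has finitely many components. We replace it by one that contains infinitely many of these vertices. Put $H=\pi_1Z\leq G$, and fix a vertex $x_0\in\wt Z$ of level $0$.

\begin{thm}\label{thm:subgroup}
The group $H$ is finitely generated and free, and there is a constant $C$ such that the following hold.
\begin{enumerate}
\item If $g\in G-H$ and $x\in\wt Z\cap g\wt Z$, then
\[\diam(\wt Z\cap g\wt Z)\leq C\log\bigl(2+d(x,Hx_0)+d(x,gHx_0)\bigr).\]
\item If $g\in G$ and $x\in\wt Z\cap g\wt Y$, then $\diam(\wt Z\cap g\wt Y)\leq C\log(2+d(x,Hx_0))$.
\item Every finite subtree of $\wt Y$ lies in a translate of $\wt Z$.
\item Every vertex of $\wt Z$ lies on a geodesic with endpoints within $C$ of $Hx_0$.
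\end{enumerate}
The subgroup $H$ is malnormal and is not quasiconvex.
\end{thm}

\begin{proof}
The first assertion follows from Lemmas~\ref{lem:Zfull} and~\ref{lem:full}, and (3) holds by the choice of component.

The intersection in (1) is convex. The level functions of $\wt Z$ and $g\wt Z$ differ on it by a constant, so they attain their minima at a common vertex $v$. Let $k$ be the larger of the two stages of $v$. A geodesic in the intersection starting at $v$ gives two distinct paths in $Z$ with the same image in $X$. They are rising, because $\wt Z$ is also convex in $\wt X_0$. By Proposition~\ref{prop:overlap}, the intersection has diameter at most $2\ell_k$. A vertex of stage $k>k_0$ has level at least $K_{k-1}$, and $\ell_k\leq2\epsilon\log_2K_{k-1}$. The level of a vertex of $\wt Z$ is at most its distance from $Hx_0$. This proves (1), and (2) follows in the same way from the assertion about zero colors.

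For (4), take a horizontal edge at the given vertex, and descend vertically to level $0$ from both of its ends. The resulting path has no subpath of length four on a $2$-cell. It is therefore full, and hence geodesic. Since levels are unbounded, $H$ is not quasiconvex. It is malnormal by (1) and Lemma~\ref{lem:full}.
\end{proof}

\section{The special group}\label{sec:group}

\subsection{Enlarging the hyperbolic group}
We first enlarge $G$ so that the cosets of $E$ become connected by chains of unbounded coarse intersections. Let $g_0=1,g_1,\dots,g_m$ be distinct elements generating $G$, and let $G'=G*\langle y\rangle$. Choose a malnormal subgroup $E_1*\langle e\rangle$ of the free group $E$, with $E_1$ of rank $m+2$. For large $N$, the subgroup
\[D=\langle e^N,(g_0y)^N,\dots,(g_my)^N\rangle\]
is free of rank $m+2$ and quasiconvex in $G'$. We may assume that $N\geq3$ and that no nontrivial power of $e^N$ equals any $g_ig_j^{-1}$. Then, in a cyclically reduced word in the generators of $D$, at most one letter $y^{\pm1}$ cancels at each end of each $(g_iy)^{\pm N}$. So every element of $D$ that is conjugate into $G$ is conjugate in $D$ into $\langle e^N\rangle$. Consequently, for $f\in G'$, the group $G\cap fDf^{-1}$ is conjugate in $G$ into $\langle e\rangle$.

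Define
\[\hG=\langle G',s\mid sDs^{-1}=E_1\rangle.\]
The subgroup $E_1$ is malnormal in $G'$ and meets each conjugate of $D$ trivially. Hence no nontrivial element fixes a path of length three in the Bass--Serre tree. By (F4), $\hG$ is torsion-free, hyperbolic and virtually special, and $G$ is quasiconvex in it.

We give $\hG$ the word metric for the generators $s$ and $s(g_iy)s^{-1}$. Since $E$ contains $se^Ns^{-1}$ and $s(g_iy)^Ns^{-1}$,
\begin{equation}\label{eq:gens}
E\cap aEa^{-1}\text{ is infinite for each generator $a$ of }\hG.
\end{equation}
Let $\mathcal Z$ be the set of $g\in G$ with $d(gx_0,\wt Z)\leq\diam X^{(1)}$. It is an $H$-invariant quasiconvex subset of $\hG$ containing $H$.

\begin{lem}\label{lem:coarse}
For each $\kappa$ there is $C$ with the following property. If $gH\neq g'H$ are cosets in $\hG$ and $x\in\nb_\kappa(g\mathcal Z)\cap\nb_\kappa(g'\mathcal Z)$, then this intersection has diameter at most
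\[C\log\bigl(2+d(x,gH)+d(x,g'H)\bigr).\]
In particular, $H$ is malnormal in $\hG$.
\end{lem}

\begin{proof}
Take $g=1$. If $g'\in G$, use Theorem~\ref{thm:subgroup}(1) and Lemma~\ref{lem:full}(2). If $g'\in G'-G$, the intersection is uniformly bounded, because $G$ is a free factor of $G'$.

Otherwise, the intersection lies uniformly close to $G$ and to an edge coset $fD$ or $fE_1$, with $f\in G'$. Up to translation by $G$, only finitely many such cosets come this close to $G$. The groups $G\cap fDf^{-1}$ and $G\cap fE_1f^{-1}$ are conjugate in $G$ into $E$. So the intersection lies uniformly close to a coset of $E$ in $G$. Now use Theorem~\ref{thm:subgroup}(2) and Lemma~\ref{lem:full}(2).
\end{proof}

\subsection{Adding flats}
Let $h_1,\dots,h_l$ be a basis of $H$. Let $Q\leq H$ be generated by powers of these elements, large enough that $Q$ is quasiconvex in $\hG$. Define
\[\Gamma=\langle\hG,z\mid[z,q]=1\text{ for all }q\in Q\rangle,\qquad P=\langle H,z\rangle\leq\Gamma.\]
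Then $\Gamma=\hG*_HP$. Since $H$ is a proper malnormal subgroup of $\hG$, the subgroup $P$ is malnormal and of infinite index in $\Gamma$.

By (F1), $\hG$ acts freely and cocompactly on a CAT(0) cube complex $\mathbf X$, and $Q$ acts cocompactly on a convex subcomplex $\mathbf Y$. Attach both ends of $(Q\backslash\mathbf Y)\times[0,1]$ to $\hG\backslash\mathbf X$ by the natural local isometry. The result is a compact nonpositively curved cube complex with fundamental group $\Gamma$. Denote its universal cover by $\mathbf W$.

\begin{lem}\label{lem:special}
There is a finite-index subgroup $\Gamma_0\leq\Gamma$ such that $\Gamma_0\backslash\mathbf W$ is special.
\end{lem}

\begin{proof}
Choose a finite-index subgroup $U\trianglelefteq\hG$ with $U\backslash\mathbf X$ special and with two further properties. First, $u\mathbf Y\cap\mathbf Y=\emptyset$ for $u\in U-Q$. Second, if a hyperplane is dual to an edge leaving $\mathbf Y$, then none of its $U$-translates crosses $\mathbf Y$. Each property asks that $U$ avoid finitely many double cosets of quasiconvex subgroups, none containing $1$. So $U$ exists by (F2).

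Let $\Gamma_0$ be the preimage of $U$ under the retraction $\Gamma\to\hG$ killing $z$. Then $\Gamma_0\backslash\mathbf W$ is obtained from $U\backslash\mathbf X$ by attaching products $Y_i\times S^1$ along embedded locally convex subcomplexes $Y_i$. The old hyperplanes keep their dual edges and their mutual crossings. The new hyperplanes are two-sided, pairwise disjoint, and do not directly self-osculate. An inter-osculation between an old and a new hyperplane is excluded by the second property.
\end{proof}

\section{Divergence}\label{sec:div}

Give $\Gamma$ the generators of $\hG$ together with $z$. The retract $\hG$ is then isometrically embedded. Theorem~\ref{thm:A} follows from Lemma~\ref{lem:special} and the two propositions of this section.

\subsection{The lower bound}
We adapt the argument with transition points that is used for relatively hyperbolic groups \cite{Sisto}. At scale $n$, its constants will be logarithmic in $n$.

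\begin{prop}\label{prop:lower}
There is $c>0$ such that $\Div_\Gamma(2n)\geq e^{cn/\log n}$ for large $n$.
\end{prop}

\begin{proof}
We work in $\hG$. Choose $\kappa$, large compared with the hyperbolicity constant, with two properties. A geodesic with endpoints in $Q$ lies in $\nb_\kappa(Q)$. A geodesic with endpoints within $t$ of $\mathcal Z$ lies in $\nb_\kappa(\mathcal Z)$, apart from end segments of length $t+\kappa$.

Let $\mathcal F$ be the family of sets $g\mathcal Z$, indexed by the cosets $gH$ that meet $B(1,n)$. By Lemma~\ref{lem:coarse}, there is an integer $L\asymp\log n$ such that, if the $2\kappa$-neighborhoods of two distinct members meet in $B(1,2n)$, then their intersection has diameter less than $L$. Call a vertex $p$ of a geodesic \emph{deep} if it is the midpoint of a subsegment of length $4L$ lying in the $\kappa$-neighborhood of a member of $\mathcal F$. Otherwise call it \emph{shallow}. Along a segment of deep vertices in $B(1,2n)$, this member is constant.

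\textbf{Triangles:} Let $p\in B(1,n)$ be shallow on the side $[x,y]$ of a geodesic triangle with third vertex $w$. We claim that one of the other two sides has a shallow vertex within $10L$ of $p$.

Suppose not. Then $x$ and $y$ are more than $10L$ from $p$. Let $p^\pm$ be the vertices of $[x,y]$ at distance $3L$ from $p$, and let $q^\pm$ be vertices of the other sides close to them. We show that $q^+$ and $q^-$ determine the same member of $\mathcal F$. This is clear if they lie on the same side. Otherwise, some point between $p^-$ and $p^+$ is close to vertices $u\in[x,w]$ and $u'\in[y,w]$. The segments of length $2L$ from $u$ and $u'$ towards $w$ are $\kappa$-close, so $u$ and $u'$ determine the same member, and hence so do $q^\pm$. Thus $p^\pm$ are within $2\kappa$ of one member. By the choice of $\kappa$, the vertex $p$ is deep, which is a contradiction.

\textbf{Halving:} The powers of $s$ form a geodesic, which meets the $\kappa$-neighborhood of each coset of $G'$ in a set of bounded diameter. So for large $n$, the identity is shallow on $[s^{-n},s^n]$. Consider a path in $\Gamma$ from $s^{-n}$ to $s^n$ avoiding $B(1,n/3)$, and let $x_0,\dots,x_J$ be its successive vertices in $\hG$. An excursion from $\hG$ leaves and returns through the same edge of the Bass--Serre tree of the HNN extension $\Gamma$. Hence consecutive $x_i$ are adjacent or lie in a common coset of $Q$.

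Suppose $10L\lceil\log_2J\rceil\leq n/4$. Repeatedly halving the sequence and applying the claim gives a shallow vertex $p\in B(1,n/4)$ on some geodesic $[x_i,x_{i+1}]$. It is at least $n/12$ from both endpoints. So the endpoints lie in a coset $gQ$, and the geodesic lies in $\nb_\kappa(gQ)$. But then $g\mathcal Z\in\mathcal F$ and $p$ is deep. This contradiction shows that $\log_2J\geq n/(40L)-1$.
\end{proof}

\subsection{The upper bound}

\begin{prop}\label{prop:upper}
$\Div_\Gamma(n)\leq e^{o(n)}$.
\end{prop}

\begin{proof}
Let $\Phi=(\Phi_1,\Phi_2)\colon\Gamma\to\hG\times\integers$ be the homomorphism that is the identity on $\hG$ and sends $z$ to $(1,1)$. Both coordinates are $1$-Lipschitz. Let $n$ be large. Call a path in $\Gamma$ \emph{admissible} if each of its vertices $v$ satisfies $|\Phi_1(v)|\geq n$ or $\Phi_2(v)\geq n$.

For each $\xi\in\partial\hG$ fix a geodesic ray $\xi(\cdot)$ from $1$ to $\xi$. Let $\lambda_n(\xi,\eta)$ be the infimal length of an admissible path from $\xi(2n)$ to $\eta(2n)$. This satisfies the triangle inequality. Using Gromov products in $\hG$, put
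\[\Delta_n(t)=\sup\{\lambda_n(\xi,\eta):(\xi|\eta)_1\geq t\}.\]
Below, $c$ denotes constants depending only on $\hG$ and $E$. By hyperbolicity, $\Delta_n(2n)\leq c$.

\textbf{Linked pairs:} Call $\theta,\theta'\in\partial\hG$ \emph{linked} if there is $C$ such that $\lambda_n(g\theta,g\theta')\leq C(n+|g|)$ for all $g\in\hG$ and all large $n$. This is a $\hG$-invariant equivalence relation.

If $q_1,q_2\in Q$ are nontrivial, then $q_1^\infty$ and $q_2^\infty$ are linked. Indeed, follow the ray to $gq_1^\infty$ outward for a distance $O(n+|g|)$, and step to a nearby vertex $gq_1^j$. Find $gq_2^{j'}$ in the same way. Join these two vertices by the path labeled $z^n\cdot q_1^{-j}q_2^{j'}\cdot z^{-n}$. The resulting path is admissible.

Each basis element $h_i$ of $H$ fixes one of the points $q^\infty$. So the equivalence class $\Lambda$ containing these points is $H$-invariant. In particular, for a fixed nontrivial $q\in Q$, it contains both ends of the line $h\langle q\rangle$ for every $h\in H$.

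\textbf{Approximating pairs in $\partial E$:} Let $v\in g\mathcal Z$. By Theorem~\ref{thm:subgroup}(4), $v$ is uniformly close to a geodesic with endpoints in $gH$. For one of these endpoints $gh$, the geodesic from $1$ to $gh$ passes uniformly close to $v$. For one of the ends of $gh\langle q\rangle$, the ray from $1$ passes uniformly close to $gh$. So $v$ is uniformly close to a ray from $1$ to a point of $g\Lambda$. By Theorem~\ref{thm:subgroup}(3), every pair in $\partial E\times\partial E$ is therefore a limit of linked pairs.

Fix a large integer $m$. By compactness there is a finite set $\mathcal P_m$ of linked pairs such that each $(\zeta,\zeta')\in\partial E\times\partial E$ satisfies $(\theta|\zeta)_1,(\theta'|\zeta')_1\geq m$ for some $(\theta,\theta')\in\mathcal P_m$.

\textbf{A recursion:} Let $n$ be large compared with $m$. Suppose $t\leq(\xi|\eta)_1<2n$, and put $t'=\lceil(\xi|\eta)_1\rceil$. Join $x_0=\xi(t'+m)$ to $x_J=\eta(t'+m)$ by a geodesic with vertices $x_i$. Then $J\leq2m+c$ and $t-c\leq|x_i|\leq3n$.

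By \eqref{eq:gens}, for $1\leq i\leq J$ the set $x_{i-1}\partial E\cap x_i\partial E$ contains the ends of a geodesic line passing within $c$ of $x_i$. Choose an end $\zeta_i$ whose ray from $1$ passes within $c$ of $x_i$. Similarly choose $\zeta_0\in x_0\partial E$ and $\zeta_{J+1}\in x_J\partial E$ whose rays pass within $c$ of $x_0$ and $x_J$ respectively. For $0\leq i\leq J$, choose $(\theta_i,\theta_i')\in x_i\mathcal P_m$ with
\[(\theta_i|\zeta_i)_{x_i}\geq m,\qquad(\theta_i'|\zeta_{i+1})_{x_i}\geq m.\]
Consider the sequence
\[\xi,\ \zeta_0,\ \theta_0,\ \theta_0',\ \zeta_1,\ \dots,\ \theta_J,\ \theta_J',\ \zeta_{J+1},\ \eta.\]
Apart from the linked pairs $(\theta_i,\theta_i')$, consecutive terms have Gromov product at least $t+m-c$ at $1$. Hence there is a constant $C_m$, independent of $n$ and $t$, with
\[\Delta_n(t)\leq6m\,\Delta_n(t+m/2)+C_mn.\]
Iterating gives $\limsup_n\frac1n\log\Delta_n(0)\leq4\log(6m)/m$. Since $m$ is arbitrary, $\Delta_n(0)\leq e^{o(n)}$.

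\textbf{Conclusion:} Let $a,b,w\in\Gamma$ with $d(a,b)\leq n$, where $w$ is the center of the ball to be avoided. If $d(w,\{a,b\})\geq n$, a geodesic from $a$ to $b$ avoids the ball. Otherwise, such a geodesic lies in $B(w,2n)$, and it visits a sequence of at most $n+1$ cosets of $\hG$.

The \emph{center} of a coset is its point $v$ with $\Phi_1(v)=\Phi_1(w)$. It satisfies $d(v,x)\leq d(w,x)$ for all $x$ in the coset. Call $x$ \emph{remote} if $3n\leq d(v,x)\leq10n$. Every point of $\hG$ is close to a ray from $1$. So any two remote points of a coset are joined by the $v$-translate of an admissible path of length $\Delta_n(0)+O(n)$. If $\Phi_2(w)\leq\Phi_2(v)$, this translate avoids the open ball $B(w,n)$. Otherwise we first apply to the admissible path the automorphism inverting $z$.

Choose $q\in Q$ with $5n\leq|q|\leq6n$. For each edge from $x$ to $xz^{\pm1}$ on the geodesic, the vertices $xq$ and $xqz^{\pm1}$ are adjacent remote points of the two cosets. Finally, $a$ lies on a bi-infinite geodesic in its coset, and one of the two rays from $a$ avoids the open ball of radius $d(a,w)/2$ about $w$. After $5n$ steps this ray reaches a remote point. The same applies to $b$. Therefore $\Div_\Gamma(n)\leq(n+1)(\Delta_n(0)+O(n))$.
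\end{proof}

\begin{cor}\label{cor:nrh}
Neither $\Gamma$ nor $\Gamma_0$ is hyperbolic relative to a collection of proper subgroups.
\end{cor}

\begin{proof}
Both groups have finite divergence, so they are one-ended. A one-ended relatively hyperbolic group has at least exponential divergence \cite[Theorem~1.3]{Sisto}.
\end{proof}

\section{Thick subsets}\label{sec:thick}

We work in $\mathbf W$ and identify $\Gamma$ with an orbit. The \emph{$z$-hyperplanes} are the translates $g(\mathbf Y\times\{\frac12\})$. They are pairwise disjoint. The \emph{coset} of such a hyperplane is $gP$, and the hyperplane lies in a uniform neighborhood of it. A \emph{rectangle} is a convex subcomplex that is a product of two finite cube complexes.

We use the standard properties of projections to convex subcomplexes. The hyperplanes crossing two convex subcomplexes are exactly those crossing the projection of one to the other. The \emph{bridge} between them, that is, the convex hull of the two projections, is the product of either projection with the interval joining a closest pair of vertices.

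\subsection{Rectangles}

\begin{lem}\label{lem:rect}
There is $C$ with the following properties. Call a rectangle \emph{large} if both factors have diameter at least $C$. All $z$-hyperplanes crossing a large rectangle have the same coset, and the rectangle lies in a uniform neighborhood of this coset. Two large rectangles crossed by sufficiently many common hyperplanes have the same coset.
\end{lem}

\begin{proof}
By hyperbolicity, $\mathbf X$ contains no rectangle whose factors both have diameter at least some $C_0$. So two translates of $\mathbf Y$ in $\mathbf X$ that are crossed by many common hyperplanes are a bounded distance apart. There are finitely many orbits of such pairs. Hence, if the number of common hyperplanes is large enough, it is infinite, and the corresponding conjugates of $Q$ have infinite intersection.

Suppose two $z$-hyperplanes are crossed by this many common hyperplanes. These also cross every $z$-hyperplane separating the two. Applying the previous paragraph to consecutive ones, and using malnormality of $P$, we see that the two $z$-hyperplanes have the same coset.

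Let $I\times J$ be a large rectangle, where $C\geq C_0$ is large. We may assume that no $z$-hyperplane is dual to $I$. If a convex subcomplex $J_0\subseteq J$ is crossed by no $z$-hyperplane, then $I\times J_0$ lies in a translate of $\mathbf X$, and so $\diam J_0<C_0$. Thus every point of the rectangle is close to a $z$-hyperplane crossing it. All these $z$-hyperplanes are crossed by the hyperplanes dual to $I$, so they have the same coset.

Let $I'\times J'$ be another large rectangle, with the same convention. If a $z$-hyperplane crosses both rectangles, we are done. Otherwise, the bound on $\diam J_0$ shows that only boundedly many of the common hyperplanes are dual to $J$ or to $J'$. The others cross a $z$-hyperplane of each rectangle, so the cosets agree.
\end{proof}

Fix an asymptotic cone of $\mathbf W$, with ultrafilter $\omega$ and scales $d_n$. A \emph{limit rectangle} is a sequence of rectangles with nonempty ultralimit, both of whose factors have diameter comparable to $d_n$ along $\omega$. We also use this name for the ultralimit. It \emph{overlaps} a subset of the cone if the projection of the subset to it has more than one point. By Lemma~\ref{lem:rect}, overlapping limit rectangles have the same coset for $\omega$-almost all $n$.

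\begin{lem}\label{lem:cone}
Let $S$ be a connected subset of the cone, with more than one point and no cut-point. Then some limit rectangle overlaps $S$. Any two that do so have the same coset for $\omega$-almost all $n$.
\end{lem}

\begin{proof}
\textbf{A criterion:} Let $V$ be the closure of a directed union of ultralimits of convex subcomplexes, and let $\pi$ be the projection to $V$. Suppose that every limit rectangle overlapping $V$ lies in $V$, and that $\pi(S)$ has more than one point. We claim that $S\subseteq V$.

First, $\pi$ is locally constant outside $V$. Otherwise there are points $u,v$, much closer to each other than to $V$, with distinct projections to one of the ultralimits in the union. Take the bridges between the corresponding subcomplexes and the convex hulls of $\{u_n,v_n\}$. They form a limit rectangle that overlaps $V$ and does not lie in $V$, which is a contradiction. Now suppose $u\in S-V$. The set of points outside $V$ projecting to $\pi(u)$ is open and closed in the complement of $\pi(u)$. So $S-\{\pi(u)\}$ is disconnected. This proves the claim.

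\textbf{Existence:} Take distinct $u,v\in S$, and let $V$ be the ultralimit of the convex hulls of $\{u_n,v_n\}$. A limit rectangle overlapping $V$ overlaps $\{u,v\}$. Suppose there is none. Then $S\subseteq V$ by the criterion. Two distinct points of $V$ at the same combinatorial distance from $u$ would span a limit rectangle in $V$. So this distance maps $S$ continuously and injectively to $\mathbb R$, and $S$ has a cut-point. This is a contradiction.

\textbf{Uniqueness:} Let $R$ overlap $S$. Let $\mathcal C$ be the set of limit rectangles joined to $R$ by a finite chain in which consecutive terms overlap. For finite $\mathcal C'\subset\mathcal C$, let $V_{\mathcal C'}$ be the ultralimit of the convex hulls of the union of its members. Let $V$ be the closure of the union of all $V_{\mathcal C'}$.

Each $\mathcal C'$ can be enlarged so that its union in the cone is connected. To do so, add the terms of the chains, and the bridges between disjoint consecutive terms. A limit rectangle overlapping $V$ overlaps some such $V_{\mathcal C'}$. Hence it overlaps the union of $\mathcal C'$, and by connectedness it overlaps one member. So it belongs to $\mathcal C$. The projection to $R$ factors through the projection to $V$, so the criterion gives $S\subseteq V$. Thus every limit rectangle overlapping $S$ belongs to $\mathcal C$.
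\end{proof}

\subsection{Thick subsets lie near cosets of $P$}

\begin{prop}\label{prop:thick}
Given a uniformly thick family of subsets of $\Gamma$, of any order, there is $\kappa$ such that each member lies in the $\kappa$-neighborhood of a coset of $P$.
\end{prop}

\begin{proof}
Suppose first that the order is $0$, with data $\omega,(d_n)$, and that the members are $\tau$-coarsely connected. Let $S$ be a member and $x\in S$. Call a rectangle \emph{$(\eta,n)$-relevant} at $x$ if it lies in $B(x,d_n/\eta)$, and if both of its factors, and the projection to it of $S\cap B(x,d_n/\eta)$, have diameter at least $\eta d_n$.

There is $\eta>0$ such that, for $\omega$-almost all $n$, every pair $(S,x)$ has a relevant rectangle. Otherwise we could choose pairs $(S_n,x_n)$ for which the supremum of the possible $\eta$ tends to $0$ along $\omega$, contradicting the existence statement of Lemma~\ref{lem:cone}. By the uniqueness statement, for $\omega$-almost all $n$, any two rectangles relevant at points of the same member at distance at most $\tau$ have the same coset. Fix one large $n$ with both properties. By coarse connectedness, all rectangles relevant at points of a given $S$ have the same coset. By Lemma~\ref{lem:rect}, $S$ lies in a uniform neighborhood of it.

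For higher orders we use induction. Since $P$ is malnormal, neighborhoods of distinct cosets of $P$ have bounded intersection. So consecutive terms of a chain lie near the same coset, and hence so does the whole member.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
By Corollary~\ref{cor:nrh}, $\Gamma_0$ is not relatively hyperbolic. Since $P$ has infinite index, Proposition~\ref{prop:thick} shows that $\Gamma$ is not thick. Thickness is a quasi-isometry invariant, so $\Gamma_0$ is not thick.
\end{proof}

\end{document}
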